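# The Koszul property of Orlik–Solomon algebras is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any given field, no algorithm decides whether the Orlik–Solomon algebra of a simple matroid of rank three is Koszul. Consequently, neither the lower central series formula nor the Rescaling Formula of Papadima and Suciu can be decided for these algebras. The proof has two steps. We complete an arbitrary partial linear space to a matroid which is Koszul exactly when the holonomy relations of the partial space are inert. We then encode Post's correspondence problem in the inertness of such relations.

## 1 Introduction and statement of results

### 1.1 Koszulness, rescaling and the LCS formula

Fix a field $\Bbbk$. Let $M$ be a finite simple matroid, with Orlik–Solomon algebra $A(M)$ and holonomy Lie algebra $\mathfrak h(M)$. When $\Bbbk=\mathbb Q$ and $M$ comes from a complex hyperplane arrangement with complement $X$, these are $H^*(X,\mathbb Q)$ and $\operatorname{gr}^*(\pi_1X)\otimes\mathbb Q$.

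Much of the rational homotopy theory of $X$ depends on whether $A(M)$ is Koszul. This property is equivalent to $X$ being a rational $K(\pi,1)$ [PY]. It implies the *LCS formula* of Kohno [Ko] and Falk–Randell [FR],
$$\prod_{n\ge1}(1-t^n)^{\dim\mathfrak h_n(M)}=\operatorname{Hilb}(A(M),-t).\tag{1}$$

More generally, let $X$ be a connected complex of finite type. Let $X[k]$ be a formal, simply-connected complex of finite type whose rational cohomology is that of $X$, with degrees multiplied by $2k+1$, where $k\ge1$. Papadima and Suciu [PS, Theorem A] proved that $H^*(X,\mathbb Q)$ is Koszul if and only if the *Rescaling Formula* holds:
$$\pi_*(\Omega X[k])\otimes\mathbb Q\;\cong\;\operatorname{gr}^*(\pi_1X)\otimes\mathbb Q,\quad\text{with degrees on the right multiplied by }2k.\tag{2}$$
One would therefore like to recognize the matroids for which $A(M)$ is Koszul.

### 1.2 The work of Shelton–Yuzvinsky and Le–Lowen–McCullough

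Shelton and Yuzvinsky [SY] showed that supersolvability is sufficient, and asked whether it is necessary; see also [Yu]. Le, Lowen and McCullough [LLM] recently gave counterexamples in every rank at least three, building on work of Falk and Proudfoot [FP]. This raises the question of what should replace supersolvability.

For general finitely presented graded algebras, undecidability phenomena go back to Anick [A2]. His constructions choose the relations freely. In a matroid, every pair of points lies on a line, and every line imposes relations of a fixed shape.

### 1.3 Undecidability

Our main result is that no effective criterion exists.

**Theorem A.** *No algorithm decides, given a simple matroid $M$ of rank three, whether $A(M)$ is Koszul over $\Bbbk$.*

In §2.3 we attach to such a matroid a finite complex $X_M$ with cohomology algebra $A(M)$.

**Corollary 1.1.** *Let $\Bbbk=\mathbb Q$, and let $M$ range over simple matroids of rank three.*

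1. *It is undecidable whether $M$ satisfies the LCS formula (1).*
2. *For each $k\ge1$, it is undecidable whether $X_M$ satisfies the Rescaling Formula (2).*
3. *No computable function of $|M|$ bounds the first degree in which (1) fails, when it does fail.*

### 1.4 Partial linear spaces

A *partial linear space* $P$ is a finite set $E$ with a family of subsets of size at least two, called *blocks*, any two of which share at most one point. A pair of points lying in no block is *free*. For a block $\beta$, put $s_\beta=\sum_{x\in\beta}x$, and define
$$\mathfrak h(P)=\mathbb L(E)/(R(P)),\qquad R(P)=\bigoplus_\beta\operatorname{span}\{[x,s_\beta]:x\in\beta\}.$$
Taking the lines of a matroid as blocks recovers $\mathfrak h(M)$. We call $P$ *inert* if
$$\operatorname{Hilb}(U\mathfrak h(P),t)^{-1}=1-|E|\,t+\sum_\beta(|\beta|-1)\,t^2 .$$

Theorem A follows from the next two results and the unsolvability of Post's correspondence problem [Po].

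**Theorem B.** *From any partial linear space $P$ one can effectively construct a simple matroid $M$ of rank three, having every block of $P$ as a line, such that $A(M)$ is Koszul if and only if $P$ is inert.*

**Theorem C.** *From any instance of Post's correspondence problem one can effectively construct a partial linear space which is inert if and only if the instance has no solution.*

**Remark 1.2.** The matroids in Theorem B come from completions of orthogonal Latin squares, and we do not claim that they are realizable. Whether Koszulness is decidable for matroids realizable over $\mathbb C$ is not settled here.

### 1.5 Organization of the paper

Section 2 collects the algebraic tools. Part I proves Theorem B, and Part II proves Theorem C. The two parts are independent.

## 2 Inert presentations

We first recall the notion of inertness, due to Anick [A1] and Halperin–Lemaire [HL], and relate it to Koszulness. The material of this section is essentially standard.

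### 2.1 The Jacobian

Graded spaces are of finite type, and $V(t)$ denotes the Hilbert series of $V$. Lie algebras carry no Koszul signs.

Let $V$ and $R$ be positively graded, and let $R\to[\mathbb L(V),\mathbb L(V)]$ be a graded linear map. Put $\mathfrak g=\langle V\mid R\rangle$ and $U=U\mathfrak g$. Let $\partial\colon T(V)\otimes V\to U\otimes V$ be the projection, and define the *Jacobian* by $J(u\otimes r)=u\,\partial r$. The sequence
$$U\otimes R\xrightarrow{\;J\;}U\otimes V\to U\to\Bbbk\to0\tag{3}$$
is exact. Hence
$$(1-V(t)+R(t))\,U(t)=1+(\ker J)(t).\tag{4}$$
The presentation is *inert* if $J$ is injective. By (4), this agrees with §1.4. For example, the usual presentation of a product of two free Lie algebras is inert.

The next lemma is a Lie analogue of an argument of Strebel [St].

**Lemma 2.1.** *Let $\mathfrak g\to\mathfrak g'$ be a map of positively graded Lie algebras, and let $f$ be a map of free left $U\mathfrak g$-modules. If $U\mathfrak g'\otimes_{U\mathfrak g}f$ is injective, then so is $f$.*

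*Proof.* With the diagonal right action, $F=U\mathfrak g'\otimes U\mathfrak g$ is a non-zero free $U\mathfrak g$-module. The submodules $U\mathfrak g'\otimes(U\mathfrak g)_{\ge i}$ form a separated filtration whose quotients are sums of copies of $U\mathfrak g'$. So $F\otimes_{U\mathfrak g}f$ is injective, and therefore so is $f$. ∎

**Lemma 2.2.** *Give $V$ an additional grading, by weight. If the components of highest weight of a homogeneous basis of $R$ form an inert presentation, then $\langle V\mid R\rangle$ is inert.*

*Proof.* Let $U^0$ be the enveloping algebra defined by these components. It surjects onto the associated graded algebra of $U$, so $U(t)\le U^0(t)$ coefficientwise. By (4), $U(t)=U^0(t)(1+(\ker J)(t))$. Hence $\ker J=0$. ∎

### 2.2 Adjoining generators

Let $S_e$, for $e\in E$, be subalgebras of a Lie algebra $\mathfrak f$. Adjoin generators $e$, subject to $[S_e,e]=0$ and to relations $R\subset\mathbb L(E)$. Comparing universal properties, the result is
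$$\Big\langle\bigoplus_eN_e\ \Big|\ U\mathfrak f\otimes R\Big\rangle\rtimes\mathfrak f,\qquad N_e=(U\mathfrak f/U\mathfrak f\,S_e)\cdot e.\tag{5}$$
If $e$ has degree one and $S_e$ is free on $r_e$ elements of degree one, the Poincaré–Birkhoff–Witt (PBW) theorem gives
$$N_e(t)=t(1-r_et)\,U\mathfrak f(t).\tag{6}$$

### 2.3 Affine spaces and matroids

Call a partial linear space $Q$ *affine* if its points are partitioned into *parallel classes* so that the free pairs are exactly the pairs within a class. Adding one new point $\infty$ to all the classes, and keeping the blocks, gives the lines of a simple matroid $M$. Every simple matroid of rank three arises in this way.

Suppose $M$ has rank three. The usual deconing isomorphisms are
$$\mathfrak h(M)=\Bbbk\times\mathfrak h(Q),\qquad A(M)=\textstyle\bigwedge(\Bbbk)\otimes\bar A,\qquad\bar A=\Bbbk\oplus V^*\oplus R(Q)^*,$$
where $V$ is spanned by the points of $Q$.

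If $\bar A$ is Koszul, then (3) is the whole Koszul resolution over its dual $U\mathfrak h(Q)$, so $J$ is injective. Conversely, if $J$ is injective, then $U\mathfrak h(Q)$ is Koszul with dual $\bar A$. Together with (4), this gives:

**Lemma 2.3.** *The following are equivalent: $A(M)$ is Koszul; $Q$ is inert; $M$ satisfies (1).*

Now consider the group generated by the points of $Q$, with the following relations. For each block, all its points but one commute with the product of its points, taken in a fixed order. Let $X_M$ be the product of $S^1$ and the presentation complex. The quadratic parts of the relators form a basis of $R(Q)$, so $H^*(X_M,\Bbbk)=A(M)$.

Corollary 1.1 now follows from Theorem A, Lemma 2.3 and [PS, Theorem A].

# Part I. Completing a partial linear space

We attach the points of $P$ to a large supersolvable space. Each point $e$ then commutes with a free subalgebra $S_e$ of the holonomy Lie algebra of that space. The difficulty is to keep these subalgebras independent in all degrees at once.

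Section 3 separates two subalgebras in a small model. Section 4 builds a space containing many copies of the model. Section 5 separates all the $S_e$ by averaging over these copies.

## 3 Two subalgebras with zero intersection

### 3.1 Adding a moving point

Let $\mathfrak c_n$ be the holonomy Lie algebra of the partial linear space with points $y_1,\dots,y_n,h_1,\dots,h_n,c$ and blocks
$$\{y_j,h_j,c\}\quad(1\le j\le n),\qquad\{y_i,h_j\}\quad(i\ne j).$$
It corresponds to the configuration space of two points in a plane with $n$ punctures. The next proof lets the first puncture move, and uses the infinitesimal form of the Fadell–Neuwirth fibration, as in [Ko].

**Lemma 3.1.** *Let $\pi$ be a permutation of $\{2,\dots,n\}$, and let $\epsilon_j\in\{0,1\}$. The elements $y_1$, $h_1$ and $s_j=y_j+h_{\pi(j)}+\epsilon_jc$, for $2\le j\le n$, freely generate a free subalgebra of $\mathfrak c_n$.*

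*Proof.* Let $F=\mathbb L(a,b,\tau_2,\dots,\tau_n)$. For distinct generators $g,g'$, let $t(g,g')$ be the derivation which sends $g$ to $[g,g']$, sends $g'$ to $[g',g]$, and kills the other generators. These derivations satisfy the infinitesimal braid relations. So there is a homomorphism $\mathfrak c_n\to F\rtimes\operatorname{Der}F$ given by
$$y_1\mapsto a,\quad h_1\mapsto b,\quad c\mapsto t(a,b),\quad y_j\mapsto t(a,\tau_j),\quad h_j\mapsto t(b,\tau_j)\quad(j\ge2).$$

By Lazard elimination, the ideal $I=(a,b)$ of $F$ is free on the elements $\operatorname{ad}(\omega)a$ and $\operatorname{ad}(\omega)b$, where $\omega$ runs over the words in the $\tau_j$. Each $s_j$ maps the $\tau_i$ into $I$. Modulo $[I,I]$ we therefore have
$$s_j(\operatorname{ad}(\omega)a)\equiv-\operatorname{ad}(\omega\tau_j)a,\qquad s_j(\operatorname{ad}(\omega)b)\equiv-\operatorname{ad}(\omega\tau_{\pi(j)})b.$$
Thus the homogeneous elements $w(a)$ and $w(b)$, for words $w$ in the $s_j$, form a free basis of $I$.

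By elimination again, the free Lie algebra on symbols $y_1,h_1,s_j$ is
$$\mathbb L(\operatorname{ad}(w)y_1,\operatorname{ad}(w)h_1)\rtimes\mathbb L(s_2,\dots,s_n).$$
The first factor injects into $F$. The second injects into $\operatorname{Der}F$, because the elements $w(a)$ are linearly independent. ∎

### 3.2 Descent

From now on $n$ is odd, and $Y=\{y_0,\dots,y_n\}$. Consider the permutations
$$u=(0\;1)(2\;3)\cdots(n-1\;\,n),\qquad v=(1\;2)(3\;4)\cdots(n-2\;\,n-1)$$
of $\{0,\dots,n\}$. Note that $u(j)\ne v(j)$ for all $j$. Reading $y_0$ and $h_0$ as zero in $\mathfrak c_n$, define homomorphisms $\phi,\psi\colon\mathbb L(Y)\to\mathfrak c_n$ by
$$\phi(y_j)=y_j+h_{u(j)},\qquad\psi(y_j)=y_j+h_{v(j)}+\delta_{jn}\,c.$$

**Proposition 3.2.** *The linear map $\phi-\psi$ is injective.*

*Proof.* By Lemma 3.1, $\phi$ is injective. So it suffices to prove that $\operatorname{im}\phi\cap\operatorname{im}\psi=0$.

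For $1\le i\le n$, set $y_j=h_j=0$ for all $j<i$. This gives a quotient of $\mathfrak c_n$ isomorphic to $\mathfrak c_{n-i+1}$. Let $\Phi_i$ and $\Psi_i$ be the images of $\phi$ and $\psi$ in this quotient. By Lemma 3.1:

- For odd $i$, the algebra $\Phi_i$ is free on the images of $y_{i-1},\dots,y_n$, while $\Psi_i$ is generated by the images of $y_i,\dots,y_n$.
- For even $i$, the same holds with $\Phi$ and $\Psi$ exchanged.

Hence $\Psi_i\to\Psi_{i+1}$ is injective for odd $i<n$, and $\Phi_i\to\Phi_{i+1}$ is injective for even $i$. In both cases, $\Phi_i\cap\Psi_i$ injects into $\Phi_{i+1}\cap\Psi_{i+1}$. Finally, $\Phi_n=\mathbb L(y_n,h_n)$ meets $\Psi_n=\Bbbk(y_n+h_n+c)$ in zero. ∎

## 4 The completion

In this section we enlarge $P$ to an affine space $Q$. We may assume that $|E|\ge2$, since adding an isolated point does not affect inertness.

### 4.1 Tests and auxiliary points

For each free pair $\{e,f\}$ of $P$, take a new point $p_{ef}$. Let $\mathcal P$ be the set of these points.

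A *test* is a pair $\theta=(e,N)$, where $e\in E$, and $N$ is either $E\setminus\{e\}$ or a singleton $\{p_{ef}\}$. For each test, choose an integer $k_\theta\ge|N|$ which is non-zero in $\Bbbk$, and identify $N$ with a subset of $\mathbb Z/k_\theta$.

Introduce *indices* $A(\theta,t)$ and $B(\theta,t)$, for $t\in\mathbb Z/k_\theta$. We say that they *belong to* $e$. For each index $i$, take a new point $c_i$. Let $\mathcal C$ be the set of these points, and put $\mathcal X=E\cup\mathcal P\cup\mathcal C$.

Every pair of points of $\mathcal X$ lies in exactly one of the following sets:

- (a) the blocks of $P$, and the triples $\{e,f,p_{ef}\}$;
- (b) for each $e$, the set formed by $e$ and all $c_i$ with $i$ an $A$-index belonging to $e$;
- (c) for each $e$, the set formed by $e$ and all $c_i$ with $i$ a $B$-index belonging to $e$;
- (d) the triples $\{x,c_{A(\theta,t)},c_{B(\theta,t+x)}\}$, where $\theta=(e,N)$ and $x\in N$;
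- (e) the pairs not contained in any of the above.

None of this depends on $n$. Below, "bounded" means bounded independently of $n$.

### 4.2 Strands

Take $n$ large. Give the sets (c) *slope* $n$. Give the sets (d) and (e) distinct slopes among $2,4,\dots,n-3$.

A *special strand* is one of these sets together with $y_j$, where $j$ is its slope. An *ordinary strand* of slope $j$ is a pair $\{x,y_j\}$, with $x\in\mathcal X$, which lies in no special strand and is not of the form $\{c_i,y_0\}$. No strand contains two points of $E$, or both $e$ and $p_{ef}$.

For each index $i$, take new points $h_{i,0},\dots,h_{i,n}$. To give a strand the *label* $l$ at $i$ means to add the point $h_{i,l}$ to it.

**Lemma 4.1.** *For large odd $n$, every strand can be given one label at each index, so that the following hold.*

1. *Two strands share at most one point.*
2. *The strand of slope $j$ through $e\in E$ has label $u(j)$ at the $A$-indices belonging to $e$, and label $v(j)$ at the $B$-indices belonging to $e$.*
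3. *The strand of slope $j$ through $c_i$ has label $j$ at $i$, and none of its labels is $0$.*
4. *For $\theta=(e,N)$ and $x\in N$, a strand has equal labels at $A(\theta,t)$ and $B(\theta,t+x)$ if and only if it contains $x$.*

*Proof.* **Prescribed labels.** First assign the labels dictated by 2 and 3. They are compatible. Indeed, if $i$ belongs to $e$, then $e$ and $c_i$ can share only the strand of type (c), and $v(n)=n$. No strand through a point of $\mathcal C$ receives the label $0$, since special strands have slope at least $2$.

A strand through $x\in N$ has received either both or neither of the two labels in 4. Any strand which has received both contains $e$, or else is of type (d) and contains $x$. Since $u(j)\ne v(j)$, condition 4 holds so far.

To check 1, suppose two strands have the same label at an index $i$ belonging to $e$. Then one contains $e$, the other contains $c_i$ but not $e$, and their slopes differ by one. So they are not both special, and they share no point of $\mathcal X\cup Y$.

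Suppose they also agree at a second index $i'$. Since one of them is ordinary, $i'$ belongs to $e$, and the second strand contains both $c_i$ and $c_{i'}$. By (b) and (c), one of $i,i'$ is an $A$-index and the other is a $B$-index. This forces $u(j)=v(j)$, where $j$ is the slope of the first strand, a contradiction.

**Remaining labels.** Two labels which 4 requires to be equal will be assigned together. A strand contains at most one point of each set $N$, so every assignment involves one index or two. Call a value *admissible* for a strand if:

- it differs from the labels already on the strand;
- it is not carried, at any index involved, by a strand meeting this one;
- it is non-zero, in case the strand meets $\mathcal C$.

Assigning an admissible value preserves 1–4. For condition 1, note that by 4 only strands through $x$ can carry the same value at both indices involved.

Treat the special strands first. They need a bounded number of assignments, and each assignment has a bounded number of inadmissible values.

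Next fix $x\in\mathcal X$, and an index (or linked pair of indices) not yet assigned on the ordinary strands through $x$. These strands are as numerous as the values not used there by the special strands through $x$, where we omit $0$ if $x\in\mathcal C$.

Each point outside $\mathcal X$ lies on at most $|\mathcal X|$ strands, and on at most one strand through $x$. Hence each of our strands has a bounded number of inadmissible values, and each of our values is inadmissible for a bounded number of these strands. By Hall's theorem, there is an admissible bijection once $n$ is large. Repeating this step completes the labelling. ∎

### 4.3 The space $Q$

We use the following theorem of Barber–Kühn–Lo–Osthus–Taylor [BKLOT] and Montgomery [Mo].

**Theorem 4.2.** *For each $r\ge3$ there are $\delta<1$ and $m_0$ with the following property. Let $G$ be an $r$-partite graph with parts of size $m\ge m_0$. Suppose that each vertex has equally many neighbours in all the other parts, and at least $\delta m$ in each. Then the edges of $G$ can be partitioned into copies of $K_r$.*

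Consider the complete multipartite graph with parts $Y$ and $\{h_{i,0},\dots,h_{i,n}\}$, one for each index $i$. The strands define edge-disjoint cliques meeting every part, with at most $|\mathcal X|$ through any vertex. For large $n$, Theorem 4.2 extends them to a partition of all the edges into such cliques.

Now discard the points $h_{i,0}$, and put $H_i=\{h_{i,1},\dots,h_{i,n}\}$. The points of $Q$ are those of $Y$, the $H_i$ and $\mathcal X$. Its blocks are:

- the strands and the additional cliques, omitting any that have shrunk to one point;
- the pairs $\{c_i,y_0\}$;
- the sets (a).

By conditions 1 and 3, the strands through any $x\in\mathcal X$ partition each $H_i$. So $Q$ is an affine space. Its parallel classes are $Y$, the $H_i$, the sets (b), and singletons. The associated matroid $M$ has rank three.

All the requirements are finite conditions. Hence $n$ and $Q$ can be found by exhaustive search.

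## 5 Inertness of the completion

### 5.1 A gluing principle

**Proposition 5.1.** *Let $P$ be inert, and let $\mathfrak f$ have an inert quadratic presentation. For $e\in E$, let $S_e\subset\mathfrak f$ be free on $r_e$ elements of degree one. Suppose that $\mathfrak f$ has a homogeneous basis $\mathcal B$ such that:*

- *each $S_e$ is spanned by a subset of $\mathcal B$;*
- *for each $b\in\mathcal B$, no two points of $E_b=\{e:b\in S_e\}$ lie in a block of $P$.*

*Adjoin to $\mathfrak f$ the generators $E$, the relations $R(P)$, and the commutators of each $e$ with the free generators of $S_e$. The resulting presentation is inert.*

*Proof.* It suffices to show that $\langle\bigoplus N_e\mid U\mathfrak f\otimes R(P)\rangle$ is inert. Indeed, by (5) and (6), the inverse Hilbert series of the whole enveloping algebra is then
$$U\mathfrak f(t)^{-1}-\sum_et(1-r_et)+\dim R(P)\,t^2,$$
as required.

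Filter $U\mathfrak f$ and the $N_e$ by PBW length, and split these filtrations to obtain weights. Lemma 2.2 reduces us to the case where $\mathfrak f$ is abelian.

For $\mathcal B'\subset\mathcal B$, consider the presentation with generators and relations
$$V_e=\Bbbk[\,b\in\mathcal B':e\notin E_b\,]\cdot e\quad(e\in E),\qquad R'=\Bbbk[\mathcal B']\otimes R(P).$$
We must show that it is inert for $\mathcal B'=\mathcal B$. Each degree involves only finitely many basis elements, so we may induct over finite sets $\mathcal B'$. For $\mathcal B'=\emptyset$, the claim is the inertness of $P$.

Let $\mathfrak n=\langle V\mid R'\rangle$ be inert, where $V=\bigoplus V_e$. Take $b\notin\mathcal B'$, of degree $d$, and put $V_b=\bigoplus_{e\in E_b}V_e$. Every relation is a sum of terms from spaces $[V_e,V_f]$, with $e\ne f$ in a common block. So killing the $V_e$ with $e\notin E_b$ defines a map $\mathfrak n\to\mathbb L(V_b)$.

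Consider $\mathfrak n'=\langle V,b\mid R',[V_b,b]\rangle$. Its Jacobian is block triangular, since $R'$ has no component along $b$. The diagonal blocks are injective by Lemma 2.1, applied to $\mathfrak n'\to\mathfrak n$ and to $\mathfrak n'\to\mathbb L(V_b)$. Thus $\mathfrak n'$ is inert.

By (5), the kernel of $\mathfrak n'\to\Bbbk b$ has the presentation attached to $\mathcal B'\cup\{b\}$. The inverse Hilbert series of its enveloping algebra is
$$\frac{1-t^d-V(t)+R'(t)+t^dV_b(t)}{1-t^d}=1-V_b(t)-\frac{V(t)-V_b(t)}{1-t^d}+\frac{R'(t)}{1-t^d}.$$
By (4), that presentation is inert. ∎

### 5.2 Averaging

Restrict $Q$ to the points outside $E\cup\mathcal P$, and let $\mathfrak f^\circ$ be the holonomy Lie algebra of the restriction. Each of its blocks contains exactly one point of $Y$. Give $Y$ weight one and the other points weight zero. Lemma 2.2 then compares $\mathfrak f^\circ$ with a product of two free Lie algebras, and shows that it is inert.

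For $x\in E\cup\mathcal P$, define $\sigma_x\colon\mathbb L(Y)\to\mathfrak f^\circ$ by sending $y_j$ to the sum of the points outside $E\cup\mathcal P$ on the strand of slope $j$ through $x$. This is a section of the projection $\mathfrak f^\circ\to\mathbb L(Y)$. Let $S_x^\circ$ be its image.

**Lemma 5.2.** *The sum $\sum_{e\in E}S_e^\circ$ is direct, and $S_e^\circ\cap S_{p_{ef}}^\circ=0$ for every free pair $\{e,f\}$.*

*Proof.* For each index $i$, killing all points except $y_1,\dots,y_n$, those of $H_i$, and $c_i$ gives a homomorphism $\rho_i\colon\mathfrak f^\circ\to\mathfrak c_n$.

Fix a test $\theta=(e,N)$. Condition 2, together with the sets (b) and (c), gives
$$\rho_{A(\theta,t)}\sigma_e=\phi,\qquad\rho_{B(\theta,t)}\sigma_e=\psi.$$
For $x\in N$, condition 4 and the sets (d) give $\rho_{A(\theta,t)}\sigma_x=\rho_{B(\theta,t+x)}\sigma_x$.

So the linear map $\sum_t(\rho_{A(\theta,t)}-\rho_{B(\theta,t)})$ vanishes on $\sum_{x\in N}S_x^\circ$. Its composite with $\sigma_e$ is $k_\theta(\phi-\psi)$, which is injective by Proposition 3.2. Hence $S_e^\circ\cap\sum_{x\in N}S_x^\circ=0$. The two kinds of tests give the two assertions. ∎

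### 5.3 Proof of Theorem B

By Lemma 2.3, we must show that $Q$ is inert if and only if $P$ is. Since $R(P)\subset R(Q)$, the "only if" part follows from Lemma 2.1, applied to $\mathfrak h(P)\to\mathfrak h(Q)$.

Assume that $P$ is inert. Give $E$ weight $0$, give $\mathcal P$ weight $1$, and give all other points weight $2$. For each block $\beta$, use the basis $[x,s_\beta]$ of its relations obtained by omitting one point of largest weight. The components of highest weight are the relations of $\mathfrak f^\circ$, the relations $R(P)$, and
$$[x,\sigma_x(y_j)]\quad(x\in E\cup\mathcal P),\qquad[e,p_{ef}].$$
By Lemma 2.2, it is enough to prove that this presentation is inert.

Let $\mathfrak f$ be the part of the presentation not involving $E$. By (5) and (6), it is inert, and
$$\mathfrak f=\mathbb L\Big(\bigoplus_{p\in\mathcal P}N_p\Big)\rtimes\mathfrak f^\circ,\qquad N_p=(U\mathfrak f^\circ/U\mathfrak f^\circ S_p^\circ)\cdot p.$$
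Let $S_e\subset\mathfrak f$ be generated by $S_e^\circ$ and the points $p_{ef}$. By Lemma 5.2 and PBW, the map $US_e^\circ\to N_{p_{ef}}$ is injective. Therefore
$$S_e=\mathbb L\Big(\bigoplus_fUS_e^\circ\cdot p_{ef}\Big)\rtimes S_e^\circ,$$
which is free on the $\sigma_e(y_j)$ and the $p_{ef}$.

Both $\mathfrak f$ and the $S_e$ are graded by multidegree in $\mathcal P$. There are three cases:

- In multidegree zero, the $S_e$ are independent, by Lemma 5.2.
- In a non-zero multidegree involving only $p_{ef}$, only $S_e$ and $S_f$ occur. Any two subspaces admit a common adapted basis, and $\{e,f\}$ is a free pair.
- In every other multidegree, at most one $S_e$ occurs.

So $\mathfrak f$ has a basis as in Proposition 5.1, and that proposition finishes the proof. ∎

# Part II. Computing with holonomy relations

A monomial in a tensor product of two free algebras can be read as a tape cut in two, and binomial relations in a module then move the cut. This is a familiar source of undecidability; compare [A2]. To realize it with blocks, we must overcome two obstacles.

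First, a block imposes more relations than the one we want. Grids of auxiliary points make the extra relations harmless. Second, the two letters exchanged by a block do not commute. Temporary letters ensure that a genuine computation never needs to commute such a pair.

## 6 A reversible machine

### 6.1 Machines

A *machine* has a finite alphabet $\Sigma$, a finite set of states, each *left-moving* or *right-moving*, and a set of rules $(q,a)\to(q',b)$. We require that no two rules have the same left side, and no two have the same right side. There is an initial state $q_0$, which occurs in no right side, and a final state $q_1$, which occurs in no left side.

A *configuration* consists of a finite word, a cut in that word, and a state $q$. A rule acts on the letter adjacent to the cut in the direction of $q$. It replaces that letter by $b$, and puts the cut on the side of $b$ indicated by $q'$. A computation is *accepting* if it leads from $q_0$ to $q_1$. It is *periodic* if it returns to its first configuration.

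### 6.2 Post's problem

An instance of Post's problem is a list of pairs $(f_i,g_i)$ of non-empty words over a finite set $\Gamma$. A solution is an equality $f_{i_1}\cdots f_{i_k}=g_{i_1}\cdots g_{i_k}$ with $k\ge1$.

**Lemma 6.1.** *From an instance one can construct a machine with no periodic computation, which has an accepting computation if and only if the instance has a solution.*

*Proof.* Form a directed graph with two distinguished vertices $o,o'$. For each $i$, attach a path from $o$ to $o'$ and a closed path at $o'$. Each of these consists of *upper* edges spelling $f_i$, followed by *lower* edges spelling $g_i$. Write $\lambda(\varepsilon)\in\Gamma$ for the symbol on an edge $\varepsilon$. Solutions correspond to paths from $o$ to $o'$ whose upper and lower words are equal.

Put $\hat\Gamma=\Gamma\sqcup\Gamma'\sqcup\{\#\}$, where $\Gamma'$ is a primed copy of $\Gamma$. The alphabet consists of $\vdash$, $\dashv$ and the pairs $(\varepsilon,\kappa)$, with $\varepsilon$ an edge and $\kappa\in\hat\Gamma$. The right-moving states are the elements of $\hat\Gamma^2$. The left-moving states are $q_0$, $q_1$, the vertices, and the elements of $\Gamma$. The rules are:

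1. $(q_0,\dashv)\to(o',\dashv)$.
2. $(\text{end of }\varepsilon,(\varepsilon,\lambda(\varepsilon)))\to(\text{origin of }\varepsilon,(\varepsilon,\lambda(\varepsilon)))$.
3. $(o,\vdash)\to((\#,\#),\vdash)$.
4. $((\gamma,\delta),(\varepsilon,\kappa))\to((\kappa,\delta),(\varepsilon,\gamma))$ for upper $\varepsilon$, and $((\gamma,\delta),(\varepsilon,\kappa))\to((\gamma,\kappa),(\varepsilon,\delta))$ for lower $\varepsilon$.
5. $((\gamma,\gamma),\dashv)\to(\gamma,\dashv)$, for $\gamma\in\Gamma$.
6. $(\gamma,(\varepsilon,\kappa))\to(\gamma,(\varepsilon,\kappa))$, for $\gamma\in\Gamma$.
7. $(\gamma,\vdash)\to((\gamma',\gamma'),\vdash)$, for $\gamma\in\Gamma$.
8. $((\#,\#),\dashv)\to(q_1,\dashv)$.

The left sides are distinct, and so are the right sides.

Starting from $q_0$, rules 1–3 check that the tape between the markers records a path from $o$ to $o'$. Let $f$ and $g$ be its upper and lower words. The $k$-th sweep to the right then delivers the $k$-th symbols from the end of $\#f$ and of $\#g$. So the machine accepts exactly when $f=g$.

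A periodic computation must turn from left to right, so it must use rule 3 or rule 7. After rule 3, no vertex state occurs again. Rule 7 increases the total number of primed symbols on the tape and in the state, and no rule decreases this number. Hence there is no periodic computation. ∎

Replace $\Sigma$ by $\Sigma\times\{0,1\}$, and let the rules preserve the second coordinate, which we call *parity*. Lemma 6.1 remains true, and each rule now has a parity.

## 7 The partial linear space of a machine

### 7.1 Letters, heads and gates

We define two disjoint sets $Z$ and $X$ of points, called *letters*. For each $a\in\Sigma$ there are *tape letters* $z_a\in Z$ and $x_a\in X$.

For each rule $(q,a)\to(q',b)$, choose a chain $\ell_0,\dots,\ell_k$, with $k=3$ or $4$, alternating between $Z$ and $X$, as follows:

- $\ell_0=z_a$ if $q$ is left-moving, and $\ell_0=x_a$ otherwise;
- $\ell_k=x_b$ if $q'$ is left-moving, and $\ell_k=z_b$ otherwise;
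- the intermediate letters are new, and belong to this rule only.

Each link $\eta=(\ell_{i-1},\ell_i)$ of a chain is called a *head*, and we write $\eta=(\operatorname{in}\eta,\operatorname{out}\eta)$. For each head, take two new points $\eta',\eta''$ and the block
$$\{\operatorname{in}\eta,\operatorname{out}\eta,\eta',\eta''\}.$$
Every pair $\{z,x\}$, with $z\in Z$ and $x\in X$, which lies in no such block is itself declared a block. We call it a *commuting pair*. In particular, each $z_a$ commutes with each $x_b$.

A *port* is a triple $(\eta,\ell,\ell')$, where $\ell$ is one of the two letters of $\eta$, and $\ell'$ is a tape letter from the other of the sets $Z,X$, of parity opposite to that of the rule of $\eta$. Then $\{\ell,\ell'\}$ is a commuting pair. A *gate* is a set of one or two ports, of one of the following kinds:

- *Internal:* $(\eta,\ell,\ell')$ and $(\eta_+,\ell,\ell')$, where $\eta,\eta_+$ are consecutive heads of a rule, and $\ell=\operatorname{out}\eta=\operatorname{in}\eta_+$.
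- *Junction:* $(\eta,\operatorname{out}\eta,\operatorname{in}\eta_+)$ and $(\eta_+,\operatorname{in}\eta_+,\operatorname{out}\eta)$. Here $\eta$ is the last head of a rule entering some state, and $\eta_+$ is the first head of a rule of the opposite parity leaving that state.
- *Initial:* a single port $(\eta,\operatorname{in}\eta,\ell')$, where $\eta$ is the first head of a rule leaving $q_0$.
- *Final:* a single port $(\eta,\operatorname{out}\eta,\ell')$, where $\eta$ is the last head of a rule entering $q_1$.

A rule is determined by either of its sides, so each port lies in at most one gate.

A gate $G$ determines a commuting pair $\{z_G,x_G\}=\{\ell,\ell'\}$. Take a $5\times5$ grid of new points for $G$. Add $z_G$ to each row and $x_G$ to each column. For each port $(\eta,\ell,\ell')$ of $G$, add $\eta'$ to one line containing $\ell'$, and $\eta''$ to another. Choose these lines all distinct, and never use the fifth row.

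The enlarged rows and columns are the remaining blocks. Since $\eta$ and $\ell'$ determine the port, two blocks share at most one point. This defines a partial linear space $P$.

### 7.2 Linear dependencies

Let $D$ be the set of points which are not letters. From now on, $\beta$ ranges over the head blocks, rows and columns. Write $s_\beta=a_\beta+\xi_\beta$, where $a_\beta$ is the sum of the letters in $\beta$, and $\xi_\beta$ is the sum of the points of $D_\beta=D\cap\beta$. Then $[a_\beta,\xi_\beta]=[a_\beta,s_\beta]\in R(P)$.

Let $\Xi\subset\Bbbk^D$ be the span of the $\xi_\beta$. Compare coefficients, first at the grid points and then at the points $\eta',\eta''$. One finds that the linear dependencies among the $\xi_\beta$ have a basis indexed by the gates:
$$\sum_{\text{rows of }G}\xi_\beta-\sum_{\text{columns of }G}\xi_\beta+\sum_{\eta\text{ in }G}\pm\,\xi_\eta=0.\tag{7}$$

### 7.3 The configuration graph

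Put $\Lambda=T(Z)\otimes T(X)$. Define a directed graph whose vertices are the pairs $(m,\eta)$, with $m$ a monomial of $\Lambda$ and $\eta$ a head. For each monomial $m$, there are:

- a *head edge* from $(m\operatorname{in}\eta,\eta)$ to $(m\operatorname{out}\eta,\eta)$, for each head $\eta$;
- a *gate edge* from $(mz_Gx_G,\eta)$ to $(mz_Gx_G,\eta_+)$, for each internal or junction gate $G$;
- a *gate half-edge* entering $(mz_Gx_G,\eta)$ for each initial gate $G$, and one leaving it for each final gate $G$.

A head edge leaves $(m,\eta)$ only if $\operatorname{in}\eta$ ends the corresponding word of $m$. A gate edge leaves it only if that word ends in a tape letter of the opposite parity, and this letter determines the gate. So at most one edge leaves each vertex. Symmetrically, at most one edge enters it.

**Lemma 7.1.** *The graph has no directed cycle. If it has a directed path from an initial to a final half-edge, then the machine has an accepting computation.*

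*Proof.* Read a monomial as a tape: its $Z$-word, then the cut, then its $X$-word reversed. Head edges alone cannot form a cycle.

Between two consecutive gate edges, a path consists of head edges of a single head $\eta$. They turn a run of copies of $\operatorname{in}\eta$ on one side of the cut into a run of copies of $\operatorname{out}\eta$ on the other side. Both runs are maximal, by the parity condition at the two gates.

Collapse every maximal run of equal letters to one cell, and discard the cells which are never rewritten. The successive heads of a rule now rewrite one cell as that rule prescribes. A junction gate passes to the rule which applies next. So a cycle gives a periodic computation, which is excluded by Lemma 6.1. A path as in the statement gives an accepting computation. ∎

## 8 Proof of Theorem C

By Lemma 6.1, it suffices to show that $P$ is inert if and only if the machine has no accepting computation.

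### 8.1 An accepting computation gives a syzygy

Take an accepting computation. Pad its tape with one extra cell at each end, and let the parities alternate along the tape. This gives a path from an initial to a final half-edge, in which head edges and gate edges alternate.

Work in the free Lie algebra on the points of $P$, modulo the ideal $I_0$ generated by the brackets of commuting pairs. Every vertex of the path has the form $(\mu\ell,\eta)$, where $\ell$ is a letter of $\eta$ representing the active cell, and $\mu$ involves only tape letters. Attach to this vertex the element $\operatorname{ad}(\mu)[\ell,\xi_\eta]$. It is well defined modulo $I_0$, because each $z_a$ commutes with each $x_b$.

The elements at the two ends of a head edge add up to $\operatorname{ad}(\mu)[a_\eta,\xi_\eta]$.

For an edge or half-edge of a gate $G$, write $\mu=\mu'\ell'$. The letters $\ell,\ell'$ commute modulo $I_0$. So by (7), a signed sum of the elements at its ends is congruent to
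$$\operatorname{ad}(\mu'x_G)\sum_{\text{rows}}[z_G,\xi_\beta]-\operatorname{ad}(\mu'z_G)\sum_{\text{columns}}[x_G,\xi_\beta].$$

Add these identities along the path, with signs chosen so that the vertex terms cancel. Writing out the resulting element of $I_0$, we obtain an identity $\sum_k\operatorname{ad}(u_k)r_k=0$ in the free Lie algebra, with $r_k\in R(P)$.

Since $\partial(\operatorname{ad}(u)r)=u\,\partial r$ for $r\in R(P)$, the element $\sum_k u_k\otimes r_k$ lies in $\ker J$. The initial gate occurs just once on the path, so each of its row relations has coefficient $\pm\mu'x_G\ne0$. Hence $P$ is not inert.

### 8.2 Separating the extra relations

Now assume that there is no accepting computation. Choose a splitting $\Bbbk^D=\Xi\oplus W$, and write $\bar d$ for the $W$-component of $d$. Give $W$ weight one, and give $\Xi$ and the letters weight zero.

For each $\beta$, choose a complement $C_\beta$ to $\Bbbk\xi_\beta$ in $\Bbbk^{D_\beta}$. Then
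$$R(P)=R_0\oplus\bigoplus_\beta[C_\beta,s_\beta],$$
where $R_0$ has weight zero, and has the following basis:

- for each $(z,x)\in Z\times X$, the element $[z,x]$ if the pair commutes, or $[z,x+\xi_\eta]$ if it lies in the block of a head $\eta$;
- the elements $[a_\beta,\xi_\beta]$.

Let $\mathfrak t$ be presented by $R_0$ and the elements $[\bar d,s_\beta]$, for $d\in C_\beta$. By Lemma 2.2, it is enough to show that this presentation is inert. Its Jacobian is block triangular, because $R_0$ has no component along $W$. We show that both diagonal blocks are injective.

### 8.3 The block of weight one

Apply Lemma 2.1 to the map $\mathfrak t\to\mathbb L(\Xi)$ which kills $W$ and the letters. We must show that
$$\sum_\beta\xi_\beta\otimes\bar d_\beta=0,\qquad d_\beta\in C_\beta,$$
forces all $d_\beta=0$. By §7.2, there are elements $w_G\in W$ such that $\bar d_\beta=w_G$ for the rows of $G$, $\bar d_\beta=-w_G$ for its columns, and $\bar d_\eta=\sum_{G\ni\eta}\pm w_G$.

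The dual of $W$ consists of the functions on $D$ which sum to zero on every $D_\beta$. Take any function $f$ of sum zero on the fifth row of $G$. Extend it by $-f$ on the grid points of the fourth row, and by zero elsewhere. The extension lies in $W^*$ and vanishes on the first row, so it kills $w_G$. Thus, for the fifth row, $d_\beta$ is killed by every such $f$, and so $d_\beta\in\Bbbk\xi_\beta\cap C_\beta=0$. Hence every $w_G$ vanishes, and with them every $\bar d_\beta$.

Finally, for any $\beta$, every function of sum zero on $D_\beta$ extends to an element of $W^*$. To see this, first choose opposite values on each pair $\eta',\eta''$, compatible with the given function. In each grid, the required row sums then total zero, and so do the required column sums. So the grid can be filled in, even with one line prescribed. It follows that $\bar d_\beta=0$ implies $d_\beta=0$.

### 8.4 The block of weight zero

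Apply Lemma 2.1 to the map $\mathfrak t\to\mathbb L(Z)\times\mathbb L(X)$ which kills $\Xi$ and $W$. Over $\Lambda$, the relation $[a_\beta,\xi_\beta]$ has Jacobian $a_\beta\otimes\xi_\beta$.

The components along the letters come only from the relations indexed by $Z\times X$. They form the Jacobian of $\mathbb L(Z)\times\mathbb L(X)$, which is injective. So an element of the kernel is a family $u_\beta\in\Lambda$ with
$$\sum_\beta u_\beta a_\beta\otimes\xi_\beta=0.$$

By §7.2, the elements $u_\beta z_G$ for the rows of $G$, and $-u_\beta x_G$ for its columns, all coincide. Their common value lies in $\Lambda z_G\cap\Lambda x_G=\Lambda z_Gx_G$. Write it as $u_Gz_Gx_G$. The remaining equations are
$$u_\eta(\operatorname{in}\eta+\operatorname{out}\eta)=\sum_{G\ni\eta}\pm\,u_Gz_Gx_G .$$

The monomials occurring in the $u_\eta$ and $u_G$ define a finite set of edges and half-edges of the configuration graph. By these equations, any vertex lying on one of them lies on two. Every vertex has at most one incoming and one outgoing edge. So if this set were non-empty, it would contain a directed cycle or a directed path from an initial to a final half-edge. Lemma 7.1 excludes both.

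Hence all $u_\eta$ and $u_G$ vanish. Since $\Lambda$ is a domain, all $u_\beta$ vanish. This proves that $P$ is inert, and completes the proofs of Theorems C and A. ∎
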